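\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spar}{spar}
\DeclareMathOperator{\psd}{psd}
\DeclareMathOperator{\Irr}{Irr}
\newcommand{\CG}{\mathbb{C}[G]}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nk}{\mathcal{N}_k}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert_p}

\begin{document}

\title[Optimal sparsity of sums of Hermitian squares]{Optimal sparsity of sums of Hermitian squares and the size of semidefinite relaxations}
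\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=H^n$ be a power of a finite group. We ask how large a semidefinite program must be in order to certify, up to a constant error, the nonnegativity of all $k$-local elements of $\CG$. For abelian $H$ the answer is $|G|^{1-\widetilde\Theta(1/k)}$. The upper bound is attained by sparse sums of Hermitian squares (SOHS), and the lower bound holds for every semidefinite relaxation. In particular, relaxations of Boolean constraint satisfaction problems of arity $k$ need matrices of size $2^{(1-O(\log^2k/k))n}$. The exponent also tends to $1$ for quartic polynomials as the error tends to zero. For an arbitrary, possibly non-abelian, group $H$, we prove that a common SOHS support needs $|G|^{1-\widetilde O(1/\sqrt k)}$ elements.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finite group. An element $f$ of the group algebra $\CG$ is \emph{nonnegative}, written $f\succeq0$, if every unitary representation maps it to a positive semidefinite matrix. This happens exactly when $f$ is a sum of Hermitian squares (SOHS),
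\[
f=\sum_i g_i^*g_i,\qquad g_i\in\CG .
\]
If the $g_i$ are required to be supported on a set $S\subseteq G$, then the search for them is a semidefinite program (SDP) with a Gram matrix of size $|S|$. The choice $S=G$ always works, but it amounts to exhaustive search. The theory of sparse SOHS, developed by Fawzi, Saunderson and Parrilo \cite{FSP} for abelian groups and by Yang, Ye and Zhi \cite{YYZ} for general finite groups, looks for much smaller supports.

We determine how much can be saved in the setting of combinatorial optimization and local Hamiltonians, and we compare sparse SOHS with all other semidefinite methods.

\subsection{Main problem and our contributions}

Fix a nontrivial finite group $H$ and let $G=H^n$. Let $B_r\subseteq G$ consist of the elements with at most $r$ non-identity coordinates. We call $f\in\CG$ \emph{$k$-local} if it is supported on $B_k$, and we put
\[
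\Nk(G)\coloneqq\{f\in\CG: f\text{ is $k$-local and }1\succeq f\succeq0\}.
\]
For $H=\Z_2$, these are the polynomials of degree at most $k$ on the Boolean cube with values in $[0,1]$.

\begin{example}[Motivating example]\label{ex:halves}
Let $G=\Z_2^n$ with $n$ even. Every $f\in\Nk(G)$ has an exact SOHS supported on the ball of radius $\lceil(n+k-1)/2\rceil$ \cite{FSP,STKI}, which contains at least half of $G$. Now let $S$ be the union of two complementary subgroups of order $2^{n/2}$. Then $S^{-1}S=G$, so every Hermitian $f$ has an SOHS on $S$ after adding the $\ell_1$-norm of its coefficients \cite[Section~5]{YYZ}. One might therefore hope that supports of size about $\sqrt{|G|}$ suffice once an error is tolerated.
\end{example}

We use two measures of size.
\begin{itemize}
\item $\spar(G;k,\delta)$ is the least size of a set $S\subseteq G$ such that $f+\delta$ has an SOHS supported on $S$ for every $f\in\Nk(G)$.
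\item $\psd(G;k,\delta)$ is the least $m$ for which there are positive semidefinite $m\times m$ matrices $Q_f$ and $T_\varphi$ with
\begin{equation}\label{eq:factor}
\varphi(f)+\delta=\tr(Q_fT_\varphi)\qquad\text{for all $f\in\Nk(G)$ and all states $\varphi$ on $\CG$.}
\end{equation}
\end{itemize}
The second measure covers all semidefinite relaxations whose feasible region is independent of the objective $f$. Indeed, by conic duality a relaxation of size $m$ with additive error $\delta$ gives a factorization \eqref{eq:factor} of size at most $m+1$; see \cite{GPT,LRS}. Taking $T_\varphi=(\varphi(u^{-1}v))_{u,v\in S}$ shows that $\psd\le\spar$. Evaluating $f$ in all irreducible representations shows that $\psd\le D(G)$, where $D(G)$ is the sum of their dimensions. For abelian groups $D(G)=|G|$.

\begin{problem}[Optimal size of certificates]\label{prob}
For fixed $k$ and $\delta\in(0,1]$, determine the growth of $\spar(H^n;k,\delta)$ and $\psd(H^n;k,\delta)$ as $n\to\infty$.
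\end{problem}

\subsection*{Our contributions}
In the following statements $C$ is an absolute constant and $n$ is sufficiently large.
\begin{enumerate}[label=(\roman*)]
\item \textbf{A power saving.} For every $H$, we have $\spar(G;k,\delta)\le 2^{-\sqrt\delta\,n/(6k)}|G|$ (Theorem~\ref{thm:upper}).

\item \textbf{A matching bound for all semidefinite programs.} Our main result, Theorem~\ref{thm:main}(a), is that $\psd(G;k,1)\ge D(G)^{1-C\log^2k/k}$. Hence for abelian $H$ and $0<\delta\le1$, there is $c=c(H,\delta)>0$ with
\begin{equation}\label{eq:main}
|G|^{1-C\log^2k/k}\ \le\ \psd(G;k,\delta)\ \le\ \spar(G;k,\delta)\ \le\ |G|^{1-c/k}.
\end{equation}
Up to a factor $O(\log^2k)$, sparse SOHS thus achieve the largest saving in the exponent that any semidefinite relaxation can achieve.

\item \textbf{Fixed degree.} For every $\tau>0$ there is $\delta>0$, independent of $n$, such that $\psd(G;4,\delta)\ge D(G)^{1-\tau}$ (Theorem~\ref{thm:main}(b)).

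\item \textbf{Non-abelian supports.} For non-abelian $H$, the number $D(G)$ is exponentially smaller than $|G|$. We show that nevertheless $\spar(G;k,1)\ge|G|^{1-C(\log k)^{3/2}/\sqrt k}$ for every $H$ (Theorem~\ref{thm:nonabelian}).
\end{enumerate}

In particular, the hope in Example~\ref{ex:halves} fails for every fixed power $|G|^{1-\tau}$. The lower bounds concern supports and relaxations that serve the whole class $\Nk(G)$. They do not bound the sparsest SOHS of an individual element.

The lower bounds are proved in two steps. A factorization of size $2^{(1-\tau)n}$ on the cube gives a resolution of the identity into matrices of norm about $2^{-\tau n}$. First, we sum these matrices over the fibers of a sparse linear map with about $\tau n$ rows. After normalization the sums have small norm, although their size is still nearly $2^n$. Second, we turn such a factorization into a sum of squares of low degree by means of random gadgets, and contradict a known degree bound. Both steps are carried out in a Schatten $p$-norm with $p$ of order $1/\tau$, where the matrix size costs only a factor $2^{n/p}$.

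\subsection{Related works}

The closest results are lower bounds for general semidefinite relaxations. Lee, Raghavendra and Steurer \cite{LRS} introduced the method of composing a hard instance for sums of squares with a gadget, and obtained the bound $2^{n^{\Omega(1)}}$ for the cut polytope. Recently, OpenAI \cite{OAI} proved the bound $2^{\Omega(n)}$ for the perfect matching polytope, and Kothari and Lin \cite{KL} proved the bound $\exp(\widetilde\Omega(n))$ for approximating constraint satisfaction problems. These results give the order of the exponent, up to logarithms in the last case. Our concern is its leading constant. For $H=\Z_2$, \eqref{eq:main} is the analogue for semidefinite relaxations of the strong exponential time hypothesis of \cite{IP}. It is unconditional, and it is not affected by the recent subexponential algorithms for sparse constraint systems (see \cite{KKN}).

A second line of work concerns the supports $B_r$. Slot and Laurent \cite{SL} showed that on $\Z_q^n$ the error of level $r$ tends to zero as $r/n\to1-1/q$. For Pauli Hamiltonians the corresponding ratio is $3/4$ \cite{KLM}; see also \cite{ABRB}. Lower bounds are known at level $n/2$ for exact certificates on the cube \cite{Lau}, and at a small linear level for constant error \cite{Gri,Sch,Tul}. Yang, Ye and Zhi \cite{YYZ} instead select supports from polynomial approximations of $\sqrt f$. Our upper bound combines their approximation with a device for absorbing its error.

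Several ideas in the proofs come from elsewhere. The hashing step is related to privacy amplification \cite{RK} and to the linear independence argument for list decoding \cite{ZP}. The second step follows the scheme of \cite{LRS}. We claim no priority for taking matrix square roots one coordinate at a time, an idea we associate with \cite{OAI}. The new ingredients are the hashing theorem, the gadgets for large $p$, and their combination.

\section{Preliminaries}

\subsection*{Notations}
\begin{itemize}
\item $\|X\|$ is the operator norm of a matrix and $\|X\|_p$ its Schatten $p$-norm. Throughout, $p$ is a positive even integer. For a random matrix, $\tn{X}\coloneqq(\E\|X\|_p^p)^{1/p}$.
\item $\Irr(G)$ is the set of irreducible unitary representations, and $n_\rho$ is the dimension of $\rho$. For $f\in\CG$ we put $\|f\|\coloneqq\max_\rho\|\rho(f)\|$.
\item A state is a linear functional on $\CG$ with $\varphi(1)=1$ and $\varphi(g^*g)\ge0$ for all $g$.
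\item $\E_y$ is the uniform average over a finite set, and $|a|$ is the number of nonzero entries of a vector $a$. Logarithms are to base $2$.
\end{itemize}

\subsection{Matrix inequalities}

\begin{lemma}[\cite{Ando}]\label{lem:ando}
If $X,Y\succeq0$, then $\|(\sqrt X-\sqrt Y)^2\|_p\le\|X-Y\|_p$.
\end{lemma}

\begin{lemma}[Noncommutative Khintchine inequality \cite{LP,Buc}]\label{lem:khin}
Let $Z_1,\dots,Z_r$ be matrices of the same shape. Let $Z_{\rm row}$ and $Z_{\rm col}$ be the block row and block column that they form. For independent uniform signs $\epsilon_j$,
\[
\tn{\textstyle\sum_j\epsilon_jZ_j}\le\sqrt p\,\max\{\|Z_{\rm row}\|_p,\|Z_{\rm col}\|_p\}\le\sqrt p\,\bigl(\textstyle\sum_j\|Z_j\|_p^2\bigr)^{1/2}.
\]
\end{lemma}

\subsection{Pseudo-expectations}

Let $P$ be a prime and $\Sigma=\{0,\dots,P-1\}$. For $a\in\Sigma^N$ put
\[
\chi_a(z)\coloneqq\prod_{i:\,a_i\ne0}\mathbf 1[z_i=a_i].
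\]
These functions form a basis of the functions on $\Sigma^N$. A function has \emph{degree at most $d$} if it is a sum of functions of at most $d$ coordinates, that is, if it is spanned by the $\chi_a$ with $|a|\le d$.

A \emph{pseudo-expectation of level $d$} is a linear functional $\pE$ on the functions of degree at most $2d$ such that $\pE1=1$ and $\pE|g|^2\ge0$ whenever $\deg g\le d$. On any $d$ coordinates it is a true expectation. The Cauchy--Schwarz inequality then gives $|\pE\chi_a|\le1$ for $|a|\le2d$. We extend $\pE$ by setting $\pE\chi_a=0$ for $|a|>2d$. A product $\chi_a\chi_{a'}$ is zero or a basis function, so
\begin{equation}\label{eq:bounded}
|\pE(\chi_a\chi_{a'})|\le1\qquad(a,a'\in\Sigma^N).
\end{equation}

\begin{theorem}[\cite{Gri,Sch,Tul}]\label{thm:xor}
There are absolute constants $\Delta\in\mathbb N$ and $c_0>0$ with the following property. For every prime $P$ and all large $N$, there is a system of $\Delta N$ equations $z_i+z_j+z_l=\beta_e$ in $N$ variables over $\F_P$ such that:
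\begin{enumerate}[label=(\alph*)]
\item every assignment violates at least a fraction $9/20$ of the equations, and at most a fraction $11/20$ if $P=2$;
\item some pseudo-expectation of level $d\ge c_0N$ satisfies each equation with probability one.
\end{enumerate}
\end{theorem}

\begin{proof}
We recall the standard argument, to show that the constants do not depend on $P$. Choose the $\beta_e$ independently and uniformly. By Chernoff's bound, a given assignment contradicts (a) with probability at most $2P^{-c\Delta N}$, where $c$ is absolute. A union bound gives (a) for a large absolute $\Delta$, whatever the triples are.

Random triples have, with high probability, the following expansion property: among any $t\le c'N$ equations, at least $t/2$ variables occur exactly once. Here $c'$ depends only on $\Delta$. Let $d=\lfloor c'N/12\rfloor$ and $\omega=e^{2\pi i/P}$. For $|w|\le2d$, set $\pE\,\omega^{w\cdot z}=\omega^{\lambda\cdot\beta}$ if $w\cdot z$ is the combination of the left-hand sides with a coefficient vector $\lambda$ satisfying $|\lambda|\le c'N$. Set it to zero if there is no such $\lambda$. Expansion forces $|\lambda|\le4d$, and makes $\lambda$ unique. It follows that the moment matrix on $\{w:|w|\le d\}$ is block diagonal, with positive semidefinite blocks of rank one. This gives (b).
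\end{proof}

\section{Supports of exponentially small density}

A polynomial approximation of the square root leaves an error of exponentially small norm. The next lemma absorbs this error using a subgroup of exponentially large index.

\begin{lemma}\label{lem:absorb}
Let $U$ be a subgroup of index $j$ in a finite group $G$, and write $G=\bigsqcup_{v\in V}v^{-1}U$. If $e=e^*\in\CG$, $\varepsilon>0$ and $\|e\|\le\varepsilon$, then $e+j\varepsilon$ has an SOHS supported on $U\cup V$.
\end{lemma}

\begin{proof}
Write $e=\sum_{v\in V}v^{-1}e_v$ with $e_v\in\mathbb C[U]$. The matrix of $e_v$ in the regular representation of $U$ is a principal submatrix of the matrix of $ve$ in that of $G$. Hence $\|e_v\|\le\varepsilon$, and $\varepsilon^2-e_v^*e_v$ is a Hermitian square in $\mathbb C[U]$. The claim follows from
\[
2\varepsilon(e+j\varepsilon)=\sum_{v\in V}(\varepsilon v+e_v)^*(\varepsilon v+e_v)+\sum_{v\in V}(\varepsilon^2-e_v^*e_v).\qedhere
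\]
\end{proof}

\begin{theorem}[Upper bound]\label{thm:upper}
Let $H$ be a nontrivial finite group, $k\ge1$ and $0<\delta\le1$. For all large $n$, the group $G=H^n$ satisfies $\spar(G;k,\delta)\le2^{-\sqrt\delta\,n/(6k)}|G|$.
\end{theorem}

\begin{proof}
Let $d=\lfloor n/(4k)\rfloor$. The function $\sqrt{t+\delta/2}$ is analytic and bounded by $2$ inside the Bernstein ellipse of $[0,1]$ with parameter $1+\sqrt\delta\ge2^{\sqrt\delta}$. By \cite[Theorem~8.2]{Tre}, a real polynomial $h$ of degree at most $d$ approximates it on $[0,1]$ within $4\delta^{-1/2}2^{-\sqrt\delta d}$. So for large $n$ and all $f\in\Nk(G)$, the element $e=f+\delta/2-h(f)^2$ satisfies
\[
\|e\|\le\varepsilon\coloneqq16\,\delta^{-1/2}2^{-\sqrt\delta d}.
\]
Let $r$ be the largest integer for which $j=|H|^r$ is at most $\delta/(2\varepsilon)$. Take the complementary subgroups $U=H^{n-r}$ and $V=H^r$. By Lemma~\ref{lem:absorb},
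\[
f+\delta=h(f)^2+(e+j\varepsilon)+(\delta/2-j\varepsilon)
\]
has an SOHS supported on $B_{n/4}\cup U\cup V$. Hoeffding's inequality gives $|B_{n/4}|\le e^{-n/8}|G|$. Moreover, $|U|=O(2^{-\sqrt\delta n/(4k)}|G|)$ and $|V|\le2^{n/4}$. All three sizes are $o(2^{-\sqrt\delta n/(6k)}|G|)$.
\end{proof}

\section{Hashing and lifting for spread families}

Both small semidefinite programs and small supports will give rise to the following object. From now on $0<\tau\le1/2$.

\begin{definition}[Spread family]
A \emph{$\tau$-spread family} on $\{0,1\}^n$ consists of a probability distribution $\pi$ and positive semidefinite matrices $(E_x)_{x\in\{0,1\}^n}$ of a common size $m\le2^n$ such that
\[
\sum_xE_x\preceq I,\qquad \|E_x\|\le2^{-\tau n}\quad\text{for all }x.
\]
It \emph{certifies} a function $h$ if there is $Q\succeq0$ with $\tr Q\le4$ and $\tr(QE_x)=\pi(x)h(x)$ for all $x$.
\end{definition}

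Whenever we say that $n$ is large, the threshold is independent of the spread family.

\subsection{Hashing by a sparse linear map}

\begin{theorem}[Sparse hashing]\label{thm:hash}
For every $\varepsilon\in(0,1)$ there is $C_\varepsilon$ with the following property. Fix a prime $q$, a number $\tau$ and an even integer $p\ge30/(\varepsilon\tau)$, and put
\[
R\coloneqq\bigl\lceil C_\varepsilon(\log q)^4\,\tau^{-1}\log(1/\tau)\bigr\rceil .
\]
Let $n$ be large and let $2^{\tau n/10}\le q^s\le2^{\tau n/8}$. For every $\tau$-spread family there is $A\in\F_q^{s\times n}$, with at most $R$ nonzero entries in each row, such that
\[
\Bigl\|\,q^s\sum_{x:\,Ax=y}E_x\Bigr\|_p\le q^{\varepsilon s}\qquad\text{for all }y\in\F_q^s.
\]
\end{theorem}

\begin{proof}
We first use $r=2s$ rows, so that $q^r\le2^{\tau n/4}$. Choose $\eta\in(0,1/2)$, depending only on $\varepsilon$, such that a Hamming ball of radius $\eta r$ in $\F_q^r$ has at most $q^{\varepsilon s/3}$ points. Put
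\[
J=\lceil\log q\rceil,\qquad\kappa=\eta/(4J),\qquad D=\lceil\kappa^{-2}\ln(24/\tau)\rceil .
\]
For $1\le j\le n$, $0\le e<J$ and $1\le l\le D$, choose independent uniform row indices $i(j,e,l)$. Let the $j$-th column of $A\in\F_q^{r\times n}$ be $a_j=\sum_{e,l}2^e\,\mathbf e_{i(j,e,l)}$.

\emph{Step 1: a good event.} For a set $I$ of rows, let $\nu_j(e,I)$ be the number of $l$ with $i(j,e,l)\in I$. Let $\mathcal G(e,I)$ be the event
\[
\sum_{j=1}^n(1-\kappa)^{\nu_j(e,I)}\le\tau n/3 .
\]
If $|I|\ge\kappa r$, the summands are independent, lie in $[0,1]$, and have mean at most $(1-\kappa^2)^D\le\tau/24$. Since $\exp(t)\le1+2t$ on $[0,1]$, the event fails with probability at most $\exp(\tau n/12-\tau n/3)=\exp(-\tau n/4)$. There are at most $J2^{\tau n/4}$ such pairs $(e,I)$. For large $n$, the intersection $\mathcal G$ of their events therefore has probability at least $1/2$.

\emph{Step 2: expansion into words.} Let $\omega=\exp(2\pi i/q)$ and $X_\theta=\sum_x\omega^{\theta\cdot Ax}E_x$ for $\theta\in\F_q^r$. The Cauchy--Schwarz inequality and $\sum_xE_x\preceq I$ give $\|X_\theta\|\le1$. We have
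\[
M(y)\coloneqq q^r\sum_{Ax=y}E_x=\sum_\theta\omega^{-\theta\cdot y}X_\theta,
\]
and hence
\begin{equation}\label{eq:words}
\max_y\|M(y)\|_p^p\le\sum_{\theta_1,\dots,\theta_p}\sqrt m\,\|X_{\theta_p}\cdots X_{\theta_1}\|_2 .
\end{equation}
Fix a word $\theta_1,\dots,\theta_p$. At time $t$, partition the rows into \emph{cells} according to the values of $\theta_1,\dots,\theta_{t-1}$. Call $\theta_t$ \emph{old} if it differs in at most $\eta r$ positions from a vector that is constant on every cell, and \emph{new} otherwise. There are at most $q^p$ cells. So each prefix has at most $q^{q^p}q^{\varepsilon s/3}$ old continuations.

\emph{Step 3: a new letter contracts.} Suppose that $\theta_t$ is new. Call a cell \emph{mixed} if no value of $\theta_t$ occupies more than a fraction $1-\eta/2$ of it. The mixed cells contain at least $\eta r/2$ rows, since otherwise the most frequent values would show that $\theta_t$ is old.

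For a mixed cell, let $b_e$ be the average of $\omega^{2^e\theta_t(i)}$ over its rows. Two independent rows $i,i'$ of the cell have $\theta_t(i)\ne\theta_t(i')$ with probability at least $\eta/2$. For every nonzero $u\in\F_q$ there is $e<J$ such that $2^eu/q$ has distance at least $1/4$ from $\Z$, because a smaller distance doubles when $e$ increases. Therefore
\[
\sum_{e<J}(1-|b_e|^2)=\E_{i,i'}\sum_{e<J}\Bigl(1-\cos\frac{2\pi2^e(\theta_t(i)-\theta_t(i'))}q\Bigr)\ge\frac\eta2,
\]
and $|b_e|\le1-\kappa$ for some $e$. By pigeonhole, one value $e_t$ works on a union $I_t$ of cells with $|I_t|\ge\kappa r$. The pair $(e_t,I_t)$ depends only on the word.

Let $\mathcal F_t$ be the $\sigma$-algebra that records the cell at time $t$ of every index $i(j,e,l)$. These $\sigma$-algebras increase with $t$. The matrices $X_{\theta_1},\dots,X_{\theta_{t-1}}$ and the event $\mathcal G(e_t,I_t)$ are $\mathcal F_t$-measurable. Given $\mathcal F_t$, the indices are independent and uniform in their cells. Thus the variables $\omega^{\theta_t\cdot a_j}$ are conditionally independent, and their conditional means satisfy $|\rho_j|\le(1-\kappa)^{\nu_j(e_t,I_t)}$. It follows that
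\[
\E[X_{\theta_t}^*X_{\theta_t}\mid\mathcal F_t]=\sum_{x,x'}c(x,x')E_xE_{x'}\preceq\|c\|\sum_xE_x^2\preceq\|c\|\,2^{-\tau n}I,
\qquad c=\bigotimes_{j=1}^n\begin{pmatrix}1&\rho_j\\ \overline{\rho_j}&1\end{pmatrix}.
\]
On $\mathcal G(e_t,I_t)$ we have $\|c\|=\prod_j(1+|\rho_j|)\le\exp(\tau n/3)\le2^{\tau n/2}$.

\emph{Step 4: summation.} Bound $\mathbf 1_{\mathcal G}$ by the product of the indicators of $\mathcal G(e_t,I_t)$ over the new letters, and condition successively on $\mathcal F_p,\dots,\mathcal F_1$. For a word with $w$ new letters, this gives
\[
\E\bigl[\mathbf 1_{\mathcal G}\|X_{\theta_p}\cdots X_{\theta_1}\|_2^2\bigr]\le m\,2^{-\tau nw/2}.
\]
So the right side of \eqref{eq:words}, multiplied by $\mathbf 1_{\mathcal G}$, has expectation at most $m(q^{q^p}q^{\varepsilon s/3}+q^r2^{-\tau n/4})^p$. Since $m^{1/p}\le2^{\varepsilon\tau n/30}\le q^{\varepsilon s/3}$, for large $n$ some $A$ satisfies
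\[
\max_y\|M(y)\|_p\le(2m)^{1/p}\bigl(q^{q^p}q^{\varepsilon s/3}+1\bigr)\le q^{\varepsilon s}.
\]
This matrix has at most $JDn$ nonzero entries. Keep its $s$ sparsest rows. Each has at most $JDn/s\le10J^2D/\tau\le R$ nonzero entries. Deleting rows replaces the matrices $M(y)$ by averages of them, which preserves the bound.
\end{proof}

\subsection{Lifting in Schatten norms}

\begin{definition}[Gadget]
Let $\mathcal Y$ be a finite set, $\Lambda>0$ and $0<\gamma\le1$. A \emph{$(p,\Lambda,\gamma)$-gadget} is a random tuple $b=(b_z)_{z\in\Sigma}$ of nonnegative functions on $\mathcal Y$, defined on a finite probability space, with two properties.
\begin{enumerate}[label=(\alph*)]
\item $\E\,b_z(y)=1$ for all $z\in\Sigma$ and $y\in\mathcal Y$.
\item For every function $K$ from $\mathcal Y$ to positive semidefinite matrices of any size, the random matrices $K[z]\coloneqq\E_y\,b_z(y)K(y)$ satisfy
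\[
\tn{K[0]}\le\Lambda\tn{K},\qquad\tn{K[z]-K[0]}\le\gamma\Lambda\tn{K}\quad(z\in\Sigma).
\]
Here $\tn K$ is taken with respect to uniform $y$.
\end{enumerate}
\end{definition}

\begin{proposition}[Lifting]\label{prop:lift}
Consider a spread family and a map $Y=(Y_1,\dots,Y_N):\{0,1\}^n\to\mathcal Y^N$, and put $M(y)=|\mathcal Y|^N\sum_{Y(x)=y}E_x$. Let $b=(b^1,\dots,b^N)$ be independent $(p,\Lambda,\gamma)$-gadgets, and let $F:\Sigma^N\to\mathbb R$ have degree at most $2d$. Suppose that for every outcome $b$, the family certifies a function $h_b$ such that
\[
h_b(x)=F(z)\qquad\text{whenever}\qquad\prod_ib^i_{z_i}(Y_i(x))\ne0 .
\]
Then every pseudo-expectation of level $d$ satisfies
\[
\pE F\ge-4\,(P^3\Lambda)^N\gamma^{d/2}\max_y\|M(y)\|_p .
\]
\end{proposition}

\begin{proof}
We construct positive semidefinite matrices $K_i(y_{i+1},\dots,y_N)$ of size $P^im$, depending on $b^1,\dots,b^i$. Start with $K_0=M$. Given $K_{i-1}$, fix $y_{i+1},\dots,y_N$ and set
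\begin{gather*}
T_z=\E_{y_i}\,b^i_z(y_i)K_{i-1}(y_i,\dots,y_N),\\
W=\Bigl[\sqrt{T_0},\ \gamma^{-1/2}\bigl(\sqrt{T_1}-\sqrt{T_0}\bigr),\ \dots,\ \gamma^{-1/2}\bigl(\sqrt{T_{P-1}}-\sqrt{T_0}\bigr)\Bigr],\qquad K_i=W^*W.
\end{gather*}
By Lemma~\ref{lem:ando},
\[
\|K_i\|_p=\|WW^*\|_p\le\|T_0\|_p+\gamma^{-1}\sum_{z\ne0}\|T_z-T_0\|_p .
\]
As $b^i$ is independent of $K_{i-1}$, property (b) gives $\tn{K_i}\le P\Lambda\tn{K_{i-1}}$, where we average over the gadgets and the remaining $y_j$. Hence $\E\|K_N\|\le(P\Lambda)^N\max_y\|M(y)\|_p$.

Define vectors in $\mathbb C^P$ by $\iota(0)=\mathbf e_0$ and $\iota(z)=\mathbf e_0+\sqrt\gamma\,\mathbf e_z$ for $z\ne0$. Then $W(\iota(z)\otimes I)=\sqrt{T_z}$, so $(\iota(z)\otimes I)^*K_i(\iota(z)\otimes I)=T_z$. Let $K_{a,a'}$, for $a,a'\in\Sigma^N$, be the $m\times m$ blocks of $K_N$. By induction, for every $z\in\Sigma^N$,
\[
\sum_{a,a'}\gamma^{(|a|+|a'|)/2}\chi_a(z)\chi_{a'}(z)K_{a,a'}
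=\E_y\prod_ib^i_{z_i}(y_i)\,M(y)=\sum_x\prod_ib^i_{z_i}(Y_i(x))\,E_x .
\]
Let $Q_b$ certify $h_b$, and put $\Gamma_{a,a'}=\tr(Q_bK_{a,a'})$. The trace of the right side against $Q_b$ is $F(z)\sum_x\pi(x)\prod_ib^i_{z_i}(Y_i(x))$. By property (a), its expectation is $F(z)$. Thus
\[
F=\E_b\sum_{a,a'}\gamma^{(|a|+|a'|)/2}\,\Gamma_{a,a'}\,\chi_a\chi_{a'} .
\]
The matrix $\Gamma$ is positive semidefinite, and its entries have modulus at most $4\|K_N\|$. The terms with $|a|,|a'|\le d$ form a sum of squares of functions of degree at most $d$, on which $\pE$ is nonnegative. There are at most $P^{2N}$ other terms. By \eqref{eq:bounded}, the value of $\pE$ on each has modulus at most $4\gamma^{d/2}\|K_N\|$.
\end{proof}

\section{Lower bounds}

We first find nonnegative polynomials that a given spread family cannot certify. We then extract spread families from factorizations and from supports.

\subsection{Polynomials of bounded degree}

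\begin{proposition}\label{prop:local}
There is an absolute constant $C_0$ with the following property. For every $\tau$, all large $n$ and every $\tau$-spread family, there is a polynomial $f:\{0,1\}^n\to[0,1]$ of degree at most $C_0\tau^{-1}\log^2(1/\tau)$ such that the family does not certify $f+1$.
\end{proposition}

\begin{proof}
Take $q=P=2$ and $\varepsilon=c_0/32$. Let $p$ be the least even integer with $p\ge30/(\varepsilon\tau)$, and put $L=\lceil\max\{2\log p,128/c_0\}\rceil$. Choose $N$ so that $s=LN$ lies in the range of Theorem~\ref{thm:hash}, and take the matrix $A$ from that theorem. Split $Ax$ into $N$ blocks $Y_i(x)\in\mathcal Y=\F_2^L$. Each block depends on at most $LR$ bits of $x$.

Let $\phi:\mathcal Y\to\{0,1\}$ be a uniformly random function, and let $b_z=2\cdot\mathbf 1[\phi=z]$. Then $0\preceq K[0]\preceq2\E_yK(y)$, and $K[1]-K[0]=2^{1-L}\sum_y\epsilon_yK(y)$ with independent signs. Lemma~\ref{lem:khin} gives
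\[
\tn{K[1]-K[0]}\le2\sqrt p\,2^{-L/2}\tn K\le2\cdot2^{-L/4}\tn K .
\]
So $b$ is a $(p,2,2^{-L/4})$-gadget.

Let $v(z)$ be the fraction of the equations of Theorem~\ref{thm:xor} that $z$ violates. For independent copies $\phi_1,\dots,\phi_N$ of $\phi$, put
\[
f_\phi(x)=10\,v\bigl(\phi_1(Y_1(x)),\dots,\phi_N(Y_N(x))\bigr)-\tfrac92 .
\]
This function takes values in $[0,1]$ and has degree at most $3LR=O(\tau^{-1}\log^2(1/\tau))$. Suppose that the family certifies every $f_\phi+1$. Proposition~\ref{prop:lift}, applied to $F=10v-7/2$, gives
\[
\tfrac72=-\pE F\le4\cdot16^N\,2^{-c_0s/8}\,2^{c_0s/32}\le4\cdot2^{-c_0s/16}.
\]
This is false for large $n$.
\end{proof}

\subsection{Quartic polynomials}

To keep the degree fixed, we read $Ax$ over the integers and use bilinear forms as gadgets. The residue of such a form modulo a small prime is not random enough. We therefore compare only values that agree modulo a highly divisible number $\sigma$.

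\begin{lemma}[Bilinear gadget]\label{lem:bilinear}
Fix $p$, $P$ and integers $W\ge q\ge3$. Put $B=pW^2$ and $\sigma=(q!)^{\lceil\log B\rceil}$. There is a constant $C_1$, depending only on these data, with the following property. For all large $L$, let
\[
\Theta=\lfloor(q/2)^{L/8}\rfloor,\qquad\mathcal Y=\{0,\dots,W-1\}^{2L}.
\]
Then there are a random quadratic polynomial $\phi$ with integer coefficients and a number $U$ such that $b_z=U\cdot\mathbf 1[\phi=\sigma z]$ is a $(p,C_1L^3,1/\Theta)$-gadget on $\mathcal Y$.
\end{lemma}

\begin{proof}
Write $y=(y',y'')$ with halves of length $L$, and put $J=\lceil Lp\log q\rceil$. Let $a$ be an $L\times L$ matrix with independent entries, each a sum of $J$ independent uniform elements of $\{0,\dots,\Theta-1\}$. Let $t$ be an independent uniform integer in $[-\sigma P,L^2W^2J\Theta]$. Let $U=O(L^3\Theta)$ be the number of its values. Set $\phi(y)=y'^{\mathsf T}ay''-t$. For given $a$, $y$ and $z$, exactly one $t$ gives $\phi(y)=\sigma z$. This proves property (a).

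Write $\mathrm e(\theta)=\exp(2\pi i\theta)$, and let $\langle\theta\rangle$ be the distance from $\theta$ to $\Z$. Then
\begin{equation}\label{eq:circle}
K[z]=U\int_0^1\mathrm e(-\theta(t+\sigma z))X_\theta\,d\theta,\qquad X_\theta=\E_y\,\mathrm e(\theta y'^{\mathsf T}ay'')K(y).
\end{equation}
Always $\tn{X_\theta}\le\tn K$. Let $\mathfrak M$ be the set of $\theta\in[0,1]$ at distance less than $1/\Theta$ from $\sigma^{-1}\Z$. We claim that
\begin{equation}\label{eq:minor}
\tn{X_\theta}\le2\Theta^{-2}\tn K\qquad(\theta\notin\mathfrak M).
\end{equation}
The set $\mathfrak M$ has measure at most $2\sigma/\Theta$, and $|\mathrm e(\theta\sigma z)-1|\le2\pi\sigma P/\Theta$ on it. So \eqref{eq:circle} and \eqref{eq:minor} give $\tn{K[0]}=O(U/\Theta)\tn K$ and $\tn{K[z]-K[0]}=O(U/\Theta^2)\tn K$, which is property (b).

To prove \eqref{eq:minor}, take independent uniform $y_1,\dots,y_p\in\mathcal Y$ and put
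\[
T=\sum_{i=1}^p(-1)^iy_i'y_i''^{\mathsf T},\qquad\psi=\E_a\,\mathrm e\Bigl(\theta\sum_{j,l}a_{jl}T_{jl}\Bigr).
\]
The entries of $T$ are integers of modulus at most $B$. Expanding $\tr(X_\theta^*X_\theta)^{p/2}$ and using the H\"older and Cauchy--Schwarz inequalities, we get
\begin{equation}\label{eq:psi}
\tn{X_\theta}^p\le\E\Bigl[|\psi|\prod_i\|K(y_i)\|_p\Bigr]\le(\E|\psi|^2)^{1/2}\,\tn K^p .
\end{equation}
If $\langle\theta T_{jl}\rangle\ge1/\Theta$ for some entry, the bound for a geometric sum gives $|\psi|\le2^{-J}$.

We show that in the remaining case $T$ vanishes over a field $\Bbbk$ that depends only on $\theta$. If no integer $1\le u\le B$ has $\langle\theta u\rangle<1/\Theta$, take $\Bbbk=\mathbb Q$. Otherwise $|\theta-r/u|<1/\Theta$ for a reduced fraction $r/u$ with $u\le B$. Since $\theta\notin\mathfrak M$, we have $u\nmid\sigma$, so $u$ has a prime factor $\ell>q$. For large $L$, the inequality $\langle\theta T_{jl}\rangle<1/\Theta$ implies $\langle rT_{jl}/u\rangle<(B+1)/\Theta<1/B$, and hence $u\mid T_{jl}$. We can then take $\Bbbk=\F_\ell$.

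A coordinate of $y_i$ takes any given value in $\Bbbk$ with probability at most $\beta=2/q$. Let $I$ be the set of $i$ for which $y_i'$ is outside the $\Bbbk$-span of $y'_1,\dots,y'_{i-1}$. A given value of $I$ occurs with probability at most $\beta^{(L-p)(p-|I|)}$. Given all $y_i'$ and the $y_i''$ with $i\notin I$, the equation $T=0$ determines the other $y_i''$ over $\Bbbk$. It therefore holds with conditional probability at most $\beta^{L|I|}$. For $L\ge2p$ we conclude that
\[
\E|\psi|^2\le4^{-J}+2^p\beta^{(L-p)p}\le2^{p+1}\beta^{Lp/2}.
\]
Now \eqref{eq:psi} gives $\tn{X_\theta}\le2\beta^{L/4}\tn K$, which implies \eqref{eq:minor}.
\end{proof}

\begin{proposition}\label{prop:quartic}
For every $\tau$ there is $\delta\in(0,1]$ with the following property. For all large $n$ and every $\tau$-spread family, there is a polynomial $f:\{0,1\}^n\to[0,1]$ of degree at most $4$ such that the family does not certify $f+\delta$.
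\end{proposition}

\begin{proof}
\emph{Constants.} Put $c_1=c_0/(4(1+\Delta))$ and $\varepsilon=c_1/100$, and fix an even $p\ge30/(\varepsilon\tau)$. The number $R$ in Theorem~\ref{thm:hash} grows only polylogarithmically in $q$. So we can choose a prime $q\ge3$ with
\[
Rq^\varepsilon\le(q/2)^{c_1/64}.
\]
Let $P>q$ be a prime and let $W=Rq$. Take $\sigma$ and $C_1$ from Lemma~\ref{lem:bilinear}, and note that $P\nmid\sigma$. Since $\Theta^{c_1/2}$ grows like $(q/2)^{c_1L/16}$, we can fix $L$ so large that the lemma applies and
\begin{equation}\label{eq:L}
P^3C_1L^3\,\Theta^{-c_1/2}(Rq^\varepsilon)^{2L}\le\tfrac12 .
\end{equation}

\emph{Hashing.} Choose $N=(1+\Delta)N_0$ so that $s=2LN$ lies in the range of Theorem~\ref{thm:hash}. Regard the resulting matrix $A$ as an integer matrix with entries in $\{0,\dots,q-1\}$. Then $Ax\in\{0,\dots,W-1\}^s$, and we split it into $N$ blocks $Y_i(x)\in\mathcal Y$. An integer fiber of $A$ is contained in a fiber modulo $q$. So the matrices of Proposition~\ref{prop:lift} satisfy $\|M(y)\|_p\le(Rq^\varepsilon)^s$.

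\emph{The polynomial.} Take the system of Theorem~\ref{thm:xor} in $N_0$ variables over $\F_P$, and add one variable for each equation $e$. For $w\in\Z^N$, define
\[
\Psi(w)=\E_e\,(w_i+w_j+w_l-Pw_e-\sigma\beta_e)^2,
\]
where $i,j,l$ are the variables of $e$ and $\beta_e\in\Sigma$. Each square is an integer, and it vanishes only if $\sigma^{-1}w\bmod P$ satisfies $e$. Hence $\Psi\ge9/20$ on $\Z^N$.

Extend the pseudo-expectation to $\Sigma^N$ by substituting $z_e=\lfloor(z_i+z_j+z_l)/P\rfloor$. The extension has level at least $\lfloor c_0N_0/3\rfloor\ge c_1N$, and it satisfies $\pE\,\Psi(\sigma z)=0$.

For independent copies $\phi_i$ of the polynomial in Lemma~\ref{lem:bilinear}, put $w_i(x)=\phi_i(Y_i(x))$. Then $\Psi(w(x))$ has degree at most $4$ in $x$. It is bounded by a constant $C_2\ge1$ that does not depend on $n$. Set
\[
f_\phi(x)=\frac{\Psi(w(x))-9/20}{C_2}\in[0,1],\qquad\delta=\frac1{5C_2}.
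\]
Suppose that the family certifies every $f_\phi+\delta$. Apply Proposition~\ref{prop:lift} to $F(z)=(\Psi(\sigma z)-1/4)/C_2$. By \eqref{eq:L} we obtain $1/(4C_2)\le4\cdot2^{-N}$, which is false for large $n$.
\end{proof}

\subsection{Semidefinite relaxations}

\begin{theorem}[Size of semidefinite relaxations]\label{thm:main}
Let $H$ be a nontrivial finite group and $G=H^n$.
\begin{enumerate}[label=(\alph*)]
\item There is an absolute constant $C$ such that $\psd(G;k,1)\ge D(G)^{1-C\log^2k/k}$ for every $k\ge2$ and all large $n$.
\item For every $\tau>0$ there is $\delta>0$ such that $\psd(G;4,\delta)\ge D(G)^{1-\tau}$ for all large $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
The diagonal matrix units of $\mathbb C[H]\cong\bigoplus_\rho\mathbb C^{n_\rho\times n_\rho}$ are $D(H)\ge2$ orthogonal projections with sum $1$. Their tensor products are projections $\Pi_x\in\CG$ indexed by a set $X$ of size $D(G)$. Encoding each coordinate in binary, we regard $X$ as a subset of $\{0,1\}^{n'}$, where $\log|X|\le n'\le2\log|X|$.

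Let $f:\{0,1\}^{n'}\to[0,1]$ have degree at most $k$. Each of its monomials involves at most $k$ factors of $H^n$, so $\tilde f=\sum_{x\in X}f(x)\Pi_x$ lies in $\Nk(G)$. For each $x\in X$, the corresponding diagonal entry is a state that takes the value $f(x)$ at $\tilde f$.

Suppose that $\psd(G;k,\delta)\le|X|^{1-\tau}$ with $\delta\le1$. Restricting \eqref{eq:factor} to these elements and states gives $f(x)+\delta=\tr(Q_fT_x)$, with matrices of size $m\le|X|^{1-\tau}$. After compressing to the range of $\E_{x\in X}T_x$ and applying a congruence, we may assume that this average is $I$. Then $\tr Q_f\le2$.

By Markov's inequality, the set $X'=\{x\in X:\tr T_x\le2m\}$ contains at least half of $X$. Let $\pi$ be uniform on $X'$. Put $E_x=T_x/|X|$ for $x\in X'$, and $E_x=0$ otherwise. For large $n$,
\[
\|E_x\|\le2|X|^{-\tau}\le2^{-\tau n'/3}.
\]
So the family is $(\tau/3)$-spread. The matrices $Q_f|X|/|X'|$ show that it certifies every $f+\delta$.

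For $\delta=1$ and $k\ge3C_0\tau^{-1}\log^2(3/\tau)$, this contradicts Proposition~\ref{prop:local}. Taking $\tau$ of order $\log^2k/k$ proves (a) for large $k$, and the remaining $k$ are covered by increasing $C$. In the same way, Proposition~\ref{prop:quartic} proves (b).
\end{proof}

The proof of Proposition~\ref{prop:local}, and hence of (a), applies unchanged to every $\delta\le1$, because $\pE F$ only decreases. Together with Theorem~\ref{thm:upper}, this proves \eqref{eq:main}.

\begin{remark}
For $H=\Z_2$, the hard polynomials in (a) come from constraint satisfaction problems with $O(n)$ constraints of arity $k$, of which at most a fraction $11/20$ can be satisfied. The proof also works for every fixed $\delta<9/2$, with the trace bound $4$ replaced by $11$. Thus a relaxation smaller than the bound in (a) assigns the value $1-o(1)$ to one of these instances.
\end{remark}

\subsection{Supports in non-abelian groups}

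For non-abelian $H$, a small support may contain the commutative subalgebra used above. We therefore choose that subalgebra at random.

\begin{theorem}[Size of supports]\label{thm:nonabelian}
There is an absolute constant $C$ such that for every nontrivial finite group $H$, every $k\ge2$ and all large $n$, the group $G=H^n$ satisfies
\[
\spar(G;k,1)\ge|G|^{1-C(\log k)^{3/2}/\sqrt k}.
\]
\end{theorem}

\begin{proof}
Suppose that $S\subseteq G$ has density $\mu\le|G|^{-\tau}$ and supports an SOHS of $f+1$ for every $f\in\Nk(G)$. Let $p$ be the least even integer with $p\ge16/\tau$, and put $b=\lceil8\log(2p)/\tau\rceil$. Split the coordinates into $r=\lfloor n/b\rfloor$ blocks, with sizes between $b$ and $2b$.

For each block $j$ and each irreducible representation of the corresponding power of $H$, choose an orthonormal basis as follows. Take the columns of the unitary Fourier matrix, and multiply its rows by independent random signs. Tensor products of these bases give a basis for each $\rho\in\Irr(G)$. Let $x$ label the resulting pairs $(\rho,v)$ of a representation and a basis vector, and define
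\[
\pi_0(x)=\frac{n_\rho}{|G|},\qquad Z_xc=\sqrt{\pi_0(x)}\sum_{u\in S}c_u\rho(u)v\quad(c\in\mathbb C^S),\qquad E_x=Z_x^*Z_x .
\]
Plancherel's formula shows that $\pi_0$ is a probability distribution and that $\sum_xE_x=I$.

Fix a label $x$. We estimate the mean of $\|E_x\|$ over the signs. We can write
\[
Z_x=\sum_{a=(a_1,\dots,a_r)}\epsilon_{1,a_1}\cdots\epsilon_{r,a_r}Z^{(a)},\qquad Z^{(a)}c=\zeta_a|G|^{-1/2}\sum_{u\in S}c_u\rho(u)\mathbf e_a,
\]
where $\zeta_a$ is a product of $r$ phases, one for each $a_j$. For a set $I$ of blocks, let $Z^I$ be the block matrix with entries $Z^{(a)}$, row index $(a_j)_{j\in I}$ and column index $(a_j)_{j\notin I}$. Apply Lemma~\ref{lem:khin} to the signs of one block at a time, as in \cite{HP}, and bound each maximum by a sum. This gives
\[
\E\|Z_x\|_p^p\le p^{pr/2}\sum_I\|Z^I\|_p^p .
\]
The phases do not affect the singular values of $Z^I$, so we drop them. Let $\rho_I$ be the tensor factor of $\rho$ on the blocks in $I$, of dimension $n_I$, and let $w_u$ be the vector of entries of $\rho_I(u)$. Since the complementary tensor factor is unitary,
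\[
Z^I(Z^I)^*=\Bigl(\frac1{|G|}\sum_{u\in S}w_uw_u^*\Bigr)\otimes\mathrm{Id} .
\]
The matrix in parentheses has trace $\mu n_I$. By Schur orthogonality, its norm is at most $1/n_I$. Hence $\|Z^I\|^2\le\min\{\mu n_I,1/n_I\}\le\sqrt\mu$. The rank of $Z^I$ is at most $n_\rho^2\le|G|$, and therefore
\[
\E\|E_x\|\le p^r(2^r|G|)^{2/p}\sqrt\mu\le(2p)^r|G|^{\tau/8-\tau/2}\le|G|^{-\tau/4}.
\]

By Markov's inequality, we can fix the signs so that $X'=\{x:\|E_x\|\le2|G|^{-\tau/4}\}$ has $\pi_0(X')\ge1/2$. Let $\pi$ be $\pi_0$ conditioned on $X'$, and replace $E_x$ by zero outside $X'$. Encode the label of each block using $\lceil\log|H|\rceil$ bits per coordinate. This embeds the labels in $\{0,1\}^{n'}$, where $\log|G|\le n'\le2\log|G|$. For large $n$ we obtain a $(\tau/9)$-spread family.

Let $f:\{0,1\}^{n'}\to[0,1]$ have degree at most $k/(2b)$. Let $\tilde f\in\CG$ act by the scalar $f(x)$ on the basis vector with label $x$. Each monomial of $f$ involves at most $k/(2b)$ blocks, so $\tilde f\in\Nk(G)$. Write $\tilde f+1=\sum_ig_i^*g_i$, where $g_i$ has coefficient vector $c_i\in\mathbb C^S$, and put $Q=\sum_ic_ic_i^*$. Then $\tr Q$ is the coefficient of the identity in $\tilde f+1$, which is at most $2$. For $x\in X'$,
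\[
\tr(QE_x)=\pi_0(x)\sum_i\|\rho(g_i)v\|^2=\pi_0(x)(f(x)+1).
\]
So the family certifies $f+1$, by means of $Q/\pi_0(X')$. Proposition~\ref{prop:local} now forces
\[
k\le18\,bC_0\tau^{-1}\log^2(9/\tau)=O(\tau^{-2}\log^3(1/\tau)).
\]
This fails when $k$ is large and $\tau$ is a suitable constant multiple of $(\log k)^{3/2}/\sqrt k$. The remaining $k$ are covered by increasing $C$.
\end{proof}

\begin{corollary}\label{cor:ball}
For every $t<1-1/|H|$ there is $k$ such that, for all large $n$, some $f\in\Nk(H^n)$ has no SOHS of $f+1$ supported on $B_{tn}$.
\end{corollary}

\begin{proof}
Hoeffding's inequality gives $|B_{tn}|\le\exp(-2(1-1/|H|-t)^2n)|G|$. Apply Theorem~\ref{thm:nonabelian}.
\end{proof}

The $d$-th support in the thresholding hierarchy of \cite{YYZ} is contained in $B_{kd}$. For $f$ as in the corollary, the element $(2f+1)/3$ has spectrum in $[1/3,1]$. Its scalar residual $\delta_d$ is nevertheless at least $1/3$ as long as $kd\le tn$.

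\begin{remark}
The proof of Theorem~\ref{thm:nonabelian} uses only the tensor structure, Plancherel's formula and Schur orthogonality. These also hold for the $4^n$ Pauli strings, with a single representation of dimension $2^n$. Hence a set of Pauli strings that certifies all $k$-local Hamiltonians up to constant relative error has at least $4^{(1-\widetilde O(1/\sqrt k))n}$ elements. In particular, the ratio $3/4$ in \cite{KLM} cannot be replaced by a smaller number valid for all $k$.
\end{remark}

\section*{Further discussion}

We have not determined the saving in the exponent exactly. For abelian groups it lies between constant multiples of $1/k$ and $\log^2k/k$. One logarithm comes from the density of the hashing matrix, and the other from the length of the gadget. For supports in non-abelian groups the gap is quadratic, because the random bases act on blocks of length about $1/\tau$. For fixed $k\ge4$ and abelian $H$, the saving tends to zero with $\delta$, but our proof gives a much slower rate than the $\sqrt\delta$ of Theorem~\ref{thm:upper}. Finally, the method does not reach degrees two and three, since it substitutes quadratic gadgets into a quadratic form.

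\end{document}
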